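\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\ch}{\mathbf{ch}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
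\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Big average projections imply BPLG]{Big average projections imply \\ big pieces of Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a subset of diameter one of an $n$-regular set in $\R^{d}$ has projections of average measure at least $\kappa$, then it meets an $O(1/\kappa)$-Lipschitz graph in measure at least $\exp(-O(\kappa^{-p}))$, where $p = p(d)$. The exponential loss is necessary. This answers questions of David--Semmes and Orponen in all dimensions, and improves the known triple exponential bound in the plane. The proof also gives a power law in Buffon's needle problem for all uniformly non-flat $n$-regular sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0 < n < d$ be integers. A closed set $E \subset \R^{d}$ is \emph{$n$-regular with constant $C_{0}$} if
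\[ C_{0}^{-1}r^{n} \leq \calH^{n}(E \cap B(x,r)) \leq C_{0}r^{n}, \qquad x \in E, \ 0 < r < \diam E. \]
Write $G(d,n)$ for the space of $n$-dimensional subspaces of $\R^{d}$, $\gamma$ for its rotation invariant probability measure, and $\pi_{V}$ for the orthogonal projection onto $V$. An \emph{$L$-Lipschitz graph} is the graph of an $L$-Lipschitz map $V \to V^{\perp}$, for some $V \in G(d,n)$.

\begin{definition}[BPLG, PBP and Favard measure]
An $n$-regular set $E$ has \emph{big pieces of Lipschitz graphs} (BPLG) if there are $L,\theta > 0$ such that each of the sets $E \cap B(x,r)$, $x \in E$, $0 < r < \diam E$, meets an $L$-Lipschitz graph in measure at least $\theta r^{n}$. It has \emph{plenty of big projections} (PBP) if there is $\delta > 0$ such that each of these sets satisfies $\calH^{n}(\pi_{V}(E \cap B(x,r))) \geq \delta r^{n}$ for all $V$ in some $\delta$-ball of $G(d,n)$. The \emph{Favard measure} of a Borel set $A \subset \R^{d}$ is
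\[ \Fav(A) := \int_{G(d,n)} \calH^{n}(\pi_{V}(A)) \, d\gamma(V). \]
\end{definition}

Orponen \cite{O} proved that PBP implies BPLG, settling a problem of David and Semmes \cite{DS2}. His theorem needs a whole ball of good planes, and it needs one at every location and scale. Our main result removes both requirements and gives explicit constants.

\begin{thm}\label{main}
There is $p = p(d) \geq 1$ with the following property. Let $E \subset \R^{d}$ be $n$-regular with constant $C_{0}$, let $0 < \kappa < 1$, and let $A \subset E$ be a Borel set with $0 < \diam A < \infty$ and
\[ \Fav(A) \geq \kappa (\diam A)^{n}. \]
Then there is a $(C/\kappa)$-Lipschitz graph $\Gamma$ such that
\begin{equation}\label{mainBound} \calH^{n}(A \cap \Gamma) \geq \exp(-C\kappa^{-p}) (\diam A)^{n}. \end{equation}
Here $C$ depends only on $d$ and $C_{0}$.
\end{thm}

The bound \eqref{mainBound} is optimal up to the value of $p$. Appendix \ref{appA} shows that, already in the plane, nothing better than $\exp(-c/\kappa)$ is possible, however large a Lipschitz constant $L(\kappa)$ one allows.

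Question 1 in \cite{O} asks for a big piece of a Lipschitz graph under the single-scale assumption that $\calH^{n}(\pi_{V}(E \cap B(0,1))) \geq \delta$ for all $V$ in a $\delta$-ball. In that case $A = E \cap B(0,1)$ satisfies $\Fav(A) \gtrsim \delta^{1 + n(d - n)}$ and $\delta^{1/n} \lesssim \diam A \leq 2$, so Theorem \ref{main} gives a positive answer for all $n$ and $d$. Applied in every ball, the theorem also answers the question of David and Semmes in \cite[p. 29]{DS3}.

\begin{cor}\label{corULFL}
An $n$-regular set $E \subset \R^{d}$ has \textup{BPLG} if and only if there is $\kappa > 0$ such that $\Fav(E \cap B(x,r)) \geq \kappa r^{n}$ for all $x \in E$ and $0 < r < \diam E$.
\end{cor}

The ``only if'' part is elementary, see \cite[Proposition 1.4]{MO}.

Theorem \ref{main} will be deduced from a polynomial estimate for the number of non-flat scales. For $x \in E$ and $r > 0$, let
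\[ \beta(x,r) := \inf_{W} \sup_{x' \in E \cap B(x,r)} \frac{\dist(x',W)}{r}, \]
where $W$ ranges over the affine $n$-planes.

\begin{thm}\label{mainBeta}
There is $c = c(d) > 0$ with the following property. Let $E \subset \R^{d}$ be $n$-regular with constant $C_{0}$ and $\diam E \geq 1$. Let $x_{0} \in E$, $0 < \epsilon \leq 1$ and $N \geq 1$. Let $\Omega$ be the union of all balls $B(x,\rho)$ such that $x \in E \cap B(x_{0},2)$, and $\beta(x,r) \geq \epsilon$ for at least $N$ dyadic radii $r \in [\rho,1]$. Then
\[ \Fav(\Omega) \lesssim_{d,C_{0}} \epsilon^{-1}N^{-c}. \]
\end{thm}

\subsection{Connection to Buffon's needle problem}
Let $E(\rho)$ be the $\rho$-neighbourhood of $E$. If $E$ is non-flat at every scale, Theorem \ref{mainBeta} applies with $N \sim \log(1/\rho)$ and gives the following.

\begin{cor}\label{corBuffon}
Let $E \subset \R^{d}$ be an $n$-regular set of diameter $1$, with constant $C_{0}$. Assume that $\beta(x,r) \geq \epsilon > 0$ for all $x \in E$ and $0 < r \leq 1$. Then
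\[ \Fav(E(\rho)) \lesssim_{d,C_{0},\epsilon} (\log(1/\rho))^{-c}, \qquad 0 < \rho < \tfrac{1}{2}, \]
with $c = c(d) > 0$.
\end{cor}

The corollary covers every self-similar set of dimension $n$ which satisfies the open set condition and is not contained in an $n$-plane. Indeed, such a set is $n$-regular \cite{H}, and each ball $B(x,r)$ centred on it contains a similar copy of the set of diameter $\gtrsim r$. Rotations and unequal contraction ratios are allowed, and the exponent does not depend on the set. By a theorem of Mattila \cite{M1}, one always has $\Fav(E(\rho)) \gtrsim (\log(1/\rho))^{-1}$, so a power of the logarithm is the correct form of decay.

\subsection{Previous and related work}
The qualitative version of Theorem \ref{main} is the Besicovitch--Federer projection theorem \cite{B,F}. Tao \cite{T} quantified it in the plane, with bounds of inverse tower type. David and Semmes \cite{DS2} derived BPLG from one big projection in every ball together with the weak geometric lemma, and Martikainen and Orponen \cite{MO} derived it from $L^{2}$-bounds for projections.

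The closest earlier result is due to D\k{a}browski \cite{D2}, who proved the case $(n,d) = (1,2)$ of Theorem \ref{main} and Corollary \ref{corULFL} with other constants. For every $\sigma > 0$, his graph has Lipschitz constant at most $\exp\exp(C\kappa^{-3 - \sigma})$ and captures measure at least $\exp(-\exp\exp(C\kappa^{-3 - \sigma}))$. The higher dimensional case is left open in \cite{D2}, and to our knowledge \cite{O} has remained the strongest result on the PBP problem there.

In Buffon's needle problem, write $N = \log(1/\rho)$. Nazarov, Peres and Volberg \cite{NPV} proved the bound $N^{-1/6 + \sigma}$ for the four corners Cantor set, and Marshall \cite{Ma} improved this to $N^{-1/5 + \sigma}$. Power laws are also known for some other product Cantor sets \cite{LZ,BLV,Ma} and for specially designed systems with rotations \cite{JMMR}. For general planar self-similar sets with equal ratios and no rotations, the best bound we know of is $\exp(-c\sqrt{\log N})$, due to Bond and Volberg \cite{BV}. For the sets in Corollary \ref{corBuffon} with $d = 2$, the estimate in \cite{D2} is a negative power of an iterated logarithm of $N$. Our exponent $c(d)$ is small, and it does not improve the exponents known for special sets.

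The proof rests on a stability statement, Proposition \ref{mainProp}. Suppose that the projections of a nested family of balls barely shrink when the number of generations is multiplied by seven. Then different branches have almost disjoint projections. We use this to show that the set of planes with big projections, once it nearly fills a ball around a typical plane, nearly fills the ball of twice the radius. Iterating, we obtain a Lipschitz graph. The tolerance in ``barely shrink'' depends only on $d$, and this is the source of the polynomial bounds.

Several ingredients come from earlier work. The idea of propagating good directions by exploiting gaps in the set is D\k{a}browski's \cite{D1,D2}, and Lemma \ref{coneLemma} is related to his estimates for cones. Pigeonholing a range of scales on which a monotone quantity is nearly constant is central in \cite{T}. A stability theorem for sets of nearly maximal Favard length was proved in \cite{CDOV}. Lemma \ref{heightLemma} uses the classical device of covering a tube by two cones, see \cite[Lemma 15.14]{M2}. Lemma \ref{packing} is an argument from \cite[Section 6]{O} with the constants tracked, and Section \ref{s:graph} follows Jones \cite{J} and David and Semmes \cite{DS2}. We do not use the Besicovitch--Federer theorem or the main theorems of \cite{O,D2}.

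\subsection{An open problem}
We have not been able to determine the best exponents.

\begin{question}
Does Theorem \ref{mainBeta}, for fixed $\epsilon$, hold with every $c < 1$? Does Theorem \ref{main} hold with every $p > 1$?
\end{question}

The first question is open even for the four corners Cantor set, for which $c = 1$ fails by a result of Bateman and Volberg \cite{BaV}.

\subsection{Notation}
Balls $B(x,r)$ are open, and $m := d - n$. For a subset $S$ of an $n$-plane we write $|S| := \calH^{n}(S)$. The centred Hardy--Littlewood maximal operator, on an $n$-plane or on $G(d,n)$, is denoted by $\calM$. We write $a \lesssim b$ for $a \leq Cb$, and $a \sim b$ for $a \lesssim b \lesssim a$. In Sections \ref{s:cubes} and \ref{s:graph} the constant $C$ may depend on $d$ and $C_{0}$. Elsewhere it depends only on $d$, unless indicated.

\section{Preliminaries on the Grassmannian and on Lipschitz maps}\label{s:prelim}

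We use the metric $\|\pi_{V} - \pi_{V'}\|$ on $G(d,n)$. A ball of radius $t \leq 1$ has $\gamma$-measure $\sim t^{nm}$. In particular, $\calM$ is of weak type $(1,1)$ on $G(d,n)$.

Given $V_{0} \in G(d,n)$, identify $\R^{d} = V_{0} \times V_{0}^{\perp}$ with $\R^{n} \times \R^{m}$. For a matrix $\theta \in \R^{n \times m}$ of Hilbert--Schmidt norm $|\theta| \leq 1$, let $V_{\theta}$ be the orthogonal complement of $\{(\theta y,y) : y \in \R^{m}\}$. This is the standard chart at $V_{0}$. In this chart $\gamma$ is comparable to Lebesgue measure, and
\begin{equation}\label{chart} \|\pi_{V_{\theta}} - \pi_{V_{0}}\| \leq |\theta|, \qquad |\pi_{V_{\theta}}(x,y)| \leq |x - \theta y|. \end{equation}

We will twice need a version of McShane's extension which tolerates errors.

\begin{lemma}\label{extension}
Let $Z \subset \R^{n}$, $\Lambda \geq 0$, $a \colon Z \to [0,\infty)$, and assume that $Y \colon Z \to \R^{m}$ satisfies
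\[ |Y(u) - Y(u')| \leq \Lambda|u - u'| + a(u) + a(u'), \qquad u,u' \in Z. \]
Then there is a $\sqrt{m}\Lambda$-Lipschitz map $f \colon \R^{n} \to \R^{m}$ with $|f - Y| \leq \sqrt{m}\,a$ on $Z$.
\end{lemma}

\begin{proof}
We may assume $Z \neq \emptyset$. Define the coordinates of $f$ by
\[ f_{k}(v) := \inf_{u \in Z} \, (Y_{k}(u) + a(u) + \Lambda|u - v|). \]
The hypothesis gives $Y_{k} - a \leq f_{k} \leq Y_{k} + a$ on $Z$. So $f_{k}$ is finite and $\Lambda$-Lipschitz.
\end{proof}

\section{Dyadic reformulations}

\subsection{Towers}
The core of the argument concerns nested families of balls, and no regular set is involved.

\begin{definition}[Towers]
A \emph{tower} is a finite rooted tree in which every vertex $Q$ carries a point $z_{Q} \in \R^{d}$, a radius $r_{Q} > 0$ and a mass $\mu(Q)$, subject to the conditions below. We write
\[ b_{Q} := B(z_{Q},r_{Q}), \qquad B_{Q} := B(z_{Q},100d\,r_{Q}), \]
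and $\ch_{t}(Q)$ for the possibly empty family of descendants $t$ generations below $Q$. For a family $\calF$ of vertices, $\mu(\calF) := \sum_{Q \in \calF} \mu(Q)$.
\begin{enumerate}
\item[(T1)] $\mu(Q) \geq r_{Q}^{n}$ and $\mu(Q) \geq \mu(\ch_{1}(Q))$.
\item[(T2)] $B_{Q'} \subset b_{Q}$ for all $Q' \in \ch_{1}(Q)$.
\end{enumerate}
A vertex $Q$ is \emph{$(t,L)$-flat} if there is an $L$-Lipschitz graph $\Gamma$ with
\[ \mu(\{Q' \in \ch_{t}(Q) : B_{Q'} \cap \Gamma \neq \emptyset\}) \geq \tfrac{1}{2}\mu(Q). \]
\end{definition}

A $(t,L)$-flat vertex is also $(t',L')$-flat for $1 \leq t' \leq t$ and $L' \geq L$. For integers $t \geq 1$, set
\[ E_{t}(Q) := \bigcup_{Q' \in \ch_{t}(Q)} B_{Q'}, \qquad g_{Q,t}(V) := \frac{|\pi_{V}E_{t}(Q)|}{\mu(Q)}, \qquad F(t) := \max_{Q} \|g_{Q,t}\|_{L^{2}(\gamma)}. \]
The functions $g_{Q,t}$ are continuous. By (T1) and (T2) they are bounded by $2^{n}$ and non-increasing in $t$. The same is therefore true of $F$.

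\begin{proposition}\label{mainProp}
There are $\eta_{0} \in (0,1)$ and $C_{\ast} \geq 1$, depending only on $d$, such that if a tower satisfies
\[ F(7t) \geq (1 - \eta_{0})F(t) > 0, \]
then it has a $(t,C_{\ast}/F(t))$-flat vertex.
\end{proposition}

Proposition \ref{mainProp} is proved in Sections \ref{s:base}--\ref{s:stable}. In the present section we derive the theorems from it.

\begin{cor}\label{decay}
There is $c_{1} = c_{1}(d) > 0$ such that if a tower has no $(t_{0},L)$-flat vertices, then
\[ F(T) \lesssim L^{-1} + (t_{0}/T)^{c_{1}}, \qquad T \geq 1. \]
\end{cor}

\begin{proof}
We may assume that $T \geq t_{0}$ and $F(T) > C_{\ast}/L$. For $t_{0} \leq t \leq T$ we have $C_{\ast}/F(t) \leq L$, so Proposition \ref{mainProp} gives $F(7t) < (1 - \eta_{0})F(t)$. Hence $F(T) \leq 2^{n}(1 - \eta_{0})^{j}$, where $j$ is the largest integer with $7^{j}t_{0} \leq T$.
\end{proof}

Since $F \leq 2^{n}$, the corollary stays true if $c_{1}$ is decreased.

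\subsection{Dyadic cubes and the proof of Theorem \ref{mainBeta}}\label{s:cubes}
Let $E$ and $\epsilon$ be as in Theorem \ref{mainBeta}. There are nested Borel partitions $\calD_{j}$, $j \geq 0$, of $E$ with the following properties, see \cite[\S 2]{DS2}. Each cube $Q \in \calD_{j}$ has side-length $\ell(Q) := 2^{-j}$ and a centre $z_{Q} \in Q$, and
\[ Q \subset B(z_{Q},K\ell(Q)), \qquad \calH^{n}(Q) \sim \ell(Q)^{n}, \]
where $K \sim 1$. Cubes of different generations are regarded as distinct. Put $r_{Q} := (K + 1)\ell(Q)$, define $b_{Q}$ and $B_{Q}$ as above, and let $\mu$ be a constant multiple of $\calH^{n}|_{E}$ such that $r_{Q}^{n} \leq \mu(Q) \lesssim r_{Q}^{n}$. Call $Q$ \emph{rough} if $\beta(x_{Q},\ell(Q)) \geq \epsilon$ for some $x_{Q} \in Q$.

\begin{lemma}\label{packing}
Let $q := 2n + 2$. If $L \geq 1$, $\Gamma$ is an $L$-Lipschitz graph and $P$ is a cube, then
\[ \sum \{\mu(Q) : Q \subset P \text{ is rough and } B_{Q} \cap \Gamma \neq \emptyset\} \lesssim (L/\epsilon)^{q}\mu(P). \]
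\end{lemma}

\begin{proof}
Let $Q$ be a cube in the sum, and write $\ell = \ell(Q)$.

Suppose first that some $x' \in E \cap B(x_{Q},\ell)$ has $\dist(x',\Gamma) \geq \epsilon\ell/4$. The set $E \cap B(x',\epsilon\ell/8)$ has measure $\gtrsim \epsilon^{n}\mu(Q)$, and its points lie at distance between $\epsilon\ell/8$ and $C\ell$ from $\Gamma$. As $Q$ varies, these sets therefore have overlap $\lesssim \log(2/\epsilon)$. They all lie within distance $C\ell(P)$ of $P$, so such cubes contribute $\lesssim \epsilon^{-n - 1}\mu(P)$.

For the remaining cubes, $E \cap B(x_{Q},\ell)$ lies within $\epsilon\ell/4$ of $\Gamma$. Let $\Gamma$ be the graph of $f \colon V \to V^{\perp}$, and $u_{Q} := \pi_{V}x_{Q}$. Since $Q$ is rough,
\begin{equation}\label{notAffine} \sup_{B(u_{Q},2\ell)} |f - a| \geq \epsilon\ell/2 \quad \text{for every affine map } a. \end{equation}
Define $\omega(u,r)^{2} := \inf_{a} r^{-n - 2}\int_{B(u,r)} |f - a|^{2}$. Dorronsoro's theorem (\cite[Theorem 2]{Do}, or \cite[Lemma 10.11]{DS1}) states that
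\begin{equation}\label{dorronsoro} \int_{B(v,\rho)} \int_{0}^{\rho} \omega(u,r)^{2} \, \frac{dr}{r} \, du \lesssim L^{2}\rho^{n}, \qquad v \in V, \ \rho > 0. \end{equation}
Let $(u,r) \in B(u_{Q},\ell) \times [4\ell,8\ell)$. The affine map $a$ which attains $\omega(u,r)$ is an $L^{2}$-projection of $f$, hence $CL$-Lipschitz. By \eqref{notAffine}, $|f - a| \geq \epsilon\ell/4$ on a ball of radius $\gtrsim \epsilon\ell/L$ inside $B(u,r)$. Thus $\omega(u,r)^{2} \gtrsim \epsilon^{2}(\epsilon/L)^{n}$.

A fixed pair $(u,r)$ arises from $\lesssim L^{n}$ cubes $Q$, because these cubes have the same side-length $\ell$ and lie within $CL\ell$ of the point of $\Gamma$ above $u$. By \eqref{dorronsoro} with $\rho \sim \ell(P)$, the remaining cubes contribute $\lesssim L^{2n + 2}\epsilon^{-n - 2}\mu(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainBeta}]
Fix an integer $k \sim 1$ with $2^{k} \geq 100d(K + 1)$. We may assume that $N$ is an integer with $N > 2k$. Let $T := \lfloor (N - 1)/k \rfloor$.

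Given $Q_{0} \in \calD_{0}$ and $J \geq 1$, form a tower with root $Q_{0}$ as follows. For $i \geq 1$, its $i$th generation consists of the rough cubes $Q \subset Q_{0}$ with $\ell(Q) \geq 2^{-J}$ which have exactly $ik$ rough strict ancestors. The cubes of one generation are disjoint, which gives (T1). Side-lengths drop by at least the factor $2^{k}$ from one generation to the next, which gives (T2).

If $B(x,\rho)$ is one of the balls defining $\Omega$ and $x \in Q_{0}$, then $B(x,\rho) \subset E_{T}(Q_{0})$ for all large $J$. Only $\lesssim 1$ roots are needed, the sets $E_{T}(Q_{0})$ increase with $J$, and $\Fav(E_{T}(Q_{0})) \leq \mu(Q_{0})F(T)$. So it suffices to estimate $F(T)$ uniformly in $J$.

If a vertex $P$ is $(t,L)$-flat with $L \geq 1$, then each of the $t$ generations below $P$ contributes at least $\mu(P)/2$ to the sum in Lemma \ref{packing}. Hence there are no $(t_{0},L)$-flat vertices for some $t_{0} \sim (L/\epsilon)^{q}$. Apply Corollary \ref{decay} with $L = T^{1/(2q)}$, assuming as we may that $c_{1} \leq 1/q$. This gives
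\[ F(T) \lesssim T^{-1/(2q)} + (\epsilon^{-q}T^{-1/2})^{c_{1}} \lesssim \epsilon^{-1}N^{-c_{1}/2}. \qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s:graph}
Rescale so that $\diam A = 1$. By subadditivity, $A$ has a Borel subset $A_{0}$ with $\diam A_{0} < 1$ and $\kappa_{0} := \Fav(A_{0}) \gtrsim \kappa$. Let $\epsilon$ be a small constant multiple of $\kappa$. By Theorem \ref{mainBeta}, with $x_{0} \in A_{0}$, there is $N \lesssim \kappa^{-2/c}$ for which $\Fav(\Omega) \leq \kappa_{0}/2$. Every $x \in A_{1} := A_{0} \setminus \Omega$ has $\beta(x,2^{-j}) \geq \epsilon$ for fewer than $N$ integers $j \geq 0$. Fix $V \in G(d,n)$ with $|\pi_{V}A_{1}| \geq \kappa_{0}/2$.

Call a ball $B = B(x,r)$, with $x \in A_{1}$ and dyadic $r \leq 1$, \emph{steep} if $\beta(x,r) < \epsilon$ and some $x' \in E$ satisfies
\begin{equation}\label{conflict} r/2 \leq |x - x'| < r \quad \text{and} \quad |\pi_{V}(x - x')| \leq \epsilon|x - x'|. \end{equation}
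In this case $E \cap B$ lies within $\epsilon r$ of an $n$-plane, and this plane is parallel to a vector $e$ with $|e| \geq r/4$ and $|\pi_{V}e| \leq 3\epsilon r$. So $\pi_{V}(E \cap B)$ lies within $C\epsilon r$ of an $(n - 1)$-plane, and $|\pi_{V}(E \cap B)| \lesssim \epsilon r^{n}$.

By the $5r$-covering theorem, the centres of all steep balls can be covered by steep balls $B_{i}$ such that the balls $\tfrac{1}{5}B_{i}$ are disjoint. Regularity gives $\sum_{i} |\pi_{V}(E \cap B_{i})| \lesssim \epsilon$. If $\epsilon/\kappa$ is small enough, the set $A_{2} := A_{1} \setminus \bigcup_{i} B_{i}$ therefore satisfies
\[ \calH^{n}(A_{2}) \geq |\pi_{V}A_{2}| \geq \kappa_{0}/4. \]
Moreover, if $x,x' \in A_{2}$ satisfy \eqref{conflict} with a dyadic $r \leq 1$, then $\beta(x,r) \geq \epsilon$ and $\beta(x',r) \geq \epsilon$.

For each $j \geq 0$, tile $\R^{d}$ by half-open cubes of side $2^{-j}/(4d)$, and colour them periodically with $(8d)^{d}$ colours, the period being $8d$ cubes in each coordinate direction. Two points with $2^{-j - 1} \leq |x - x'| < 2^{-j}$ then have different $j$-colours. Choose colours $\xi_{0},\xi_{1},\ldots$ independently and uniformly at random. Let $A_{\xi}$ consist of those $x \in A_{2}$ whose $j$-colour is $\xi_{j}$ for every $j$ with $\beta(x,2^{-j}) \geq \epsilon$.

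Each point of $A_{2}$ lies in $A_{\xi}$ with probability at least $(8d)^{-dN}$. So for some $\xi$,
\[ \calH^{n}(A_{\xi}) \geq (8d)^{-dN}\kappa_{0}/4 \geq \exp(-C\kappa^{-2/c}). \]
No two points of $A_{\xi}$ satisfy \eqref{conflict} with a dyadic $r \leq 1$. Hence $|\pi_{V}(x - x')| \geq \epsilon|x - x'|$ on $A_{\xi}$. By Kirszbraun's theorem, $A_{\xi}$ lies on an $\epsilon^{-1}$-Lipschitz graph over $V$. \qed

\section{Construction of a base plane}\label{s:base}

We now start the proof of Proposition \ref{mainProp}. It involves two small parameters. The first, $\delta$, depends only on $d$ and is fixed in Lemma \ref{heightLemma}. The second, $\eta$, is chosen afterwards, small in terms of $d$ and $\delta$. We take $\eta_{0} := \eta^{3}$. Implicit constants do not depend on $\delta$ or $\eta$.

Write $F := F(t)$, and let $R$ be a vertex which attains $F(7t)$. Keep only $R$ and the families $\calQ_{i} := \ch_{it}(R)$, $1 \leq i \leq 7$, and put $\calQ_{0} := \{R\}$. This is again a tower, and \emph{all notation refers to the new tower from now on}. After a dilation we may assume $\mu(R) = 1$, so that $\mu(\calQ_{i}) \leq 1$ for all $i$. With $g := g_{R,7}$ and $g_{P} := g_{P,1}$, we know that
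\[ \|g\|_{2} \geq (1 - \eta^{3})F, \qquad \|g_{P}\|_{2} \leq F \quad \text{for all } P. \]
Our task is to find a $(1,L)$-flat vertex with $L \lesssim 1/(\eta F)$.

\subsection{Almost disjoint projections}
Define
\[ \err(V) := \sum_{i = 0}^{6} \sum_{P \in \calQ_{i}} \mu(P)\,|g_{P}(V) - g(V)|. \]
For $0 \leq i \leq 6$, the sets $E_{1}(P)$, $P \in \calQ_{i}$, cover $E_{7}(R)$. Therefore
\begin{equation}\label{sandwich} g(V) \leq \Big| \bigcup_{P \in \calQ_{i}} \pi_{V}E_{1}(P) \Big| \leq \sum_{P \in \calQ_{i}} \mu(P)g_{P}(V) \leq g(V) + \err(V). \end{equation}
Expanding the square and using the lower bound in \eqref{sandwich}, we find
\[ \sum_{P \in \calQ_{i}} \mu(P)\|g_{P} - g\|_{2}^{2} \leq F^{2} - 2\|g\|_{2}^{2} + \|g\|_{2}^{2} \lesssim \eta^{3}\|g\|_{2}^{2}. \]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{errL2} \|\err\|_{2}^{2} \lesssim \eta^{3}\|g\|_{2}^{2}. \end{equation}

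For $1 \leq i \leq 6$, let $O_{i}(V)$ be the set of points which lie in $\pi_{V}E_{1}(P)$ for two different $P \in \calQ_{i}$. By \eqref{sandwich}, $|O_{i}(V)| \leq \err(V)$. For $Q \in \calQ_{6}$, let $Q^{i} \in \calQ_{i}$ denote the ancestor of $Q$, and set
\[ S_{Q}(V) := \pi_{V}E_{1}(Q) \setminus \bigcup_{i = 1}^{6} O_{i}(V) \subset \pi_{V}b_{Q}. \]
These sets are disjoint, and their total measure is at least $g(V) - 6\err(V)$. By \eqref{sandwich}, the non-negative numbers $\mu(Q)g_{Q}(V) - |S_{Q}(V)|$ add up to at most $7\err(V)$. Consequently,
\begin{equation}\label{shares} \sum_{Q \in \calQ_{6}} \big| \, |S_{Q}(V)| - g(V)\mu(Q) \big| \leq 8\err(V). \end{equation}
Since $S_{Q}(V) \subset \pi_{V}E_{1}(Q^{i}) \setminus O_{i}(V)$, we also have the following separation property for $1 \leq i \leq 5$:
\begin{equation}\label{sep} P \in \calQ_{i + 1} \ \text{ and } \ S_{Q}(V) \cap \pi_{V}B_{P} \neq \emptyset \quad \Longrightarrow \quad P \in \ch_{1}(Q^{i}). \end{equation}

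\subsection{Choosing a level}
For $\lambda \in 2^{\mathbb{Z}}$, consider the subsets
\[ \calU_{\lambda} := \{\lambda \leq g < 2\lambda\}, \qquad \calV_{\lambda} := \{g \geq \lambda/2\}, \qquad \calX_{\lambda} := \{\err > \eta\lambda\} \]
of $G(d,n)$. By \eqref{errL2},
\[ \sum_{\lambda} \lambda^{2}\big(\gamma(\calV_{\lambda}) + \eta^{-1}\gamma(\calX_{\lambda})\big) \lesssim \|g\|_{2}^{2} + \eta^{-3}\|\err\|_{2}^{2} \lesssim \|g\|_{2}^{2}. \]
On the other hand, the set $\{g \geq \|g\|_{2}/2\}$ carries at least three quarters of $\int g^{2} \, d\gamma$, so
\[ \sum_{\lambda \geq \|g\|_{2}/4} \lambda^{2}\gamma(\calU_{\lambda}) \gtrsim \|g\|_{2}^{2}. \]
We may therefore fix $\lambda$ such that, dropping the subscripts,
\begin{equation}\label{level} F \lesssim \lambda \leq 2^{n}, \qquad 0 < \gamma(\calV) \lesssim \gamma(\calU), \qquad \gamma(\calX) \lesssim \eta\gamma(\calU). \end{equation}

\subsection{Light tubes}
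Say that $Q,Q' \in \calQ_{6}$ are \emph{far} from each other if they have different parents. For $V \in G(d,n)$, the mass of the far vertices in a tube around $z_{Q}$ is
\[ M_{V}(Q,\rho) := \mu(\{Q' \text{ far from } Q : |\pi_{V}(z_{Q'} - z_{Q})| \leq \rho\}). \]
Call the pair $(Q,V)$ \emph{good} if
\begin{equation}\label{good} M_{V}(Q,r_{Q}) \leq \delta r_{Q}^{n}/\lambda \quad \text{and} \quad M_{V}(Q,\rho) \leq C_{1}\rho^{n}/\lambda \ \text{ for all } \rho \geq r_{Q}, \end{equation}
where $C_{1} := 4^{n + 1} + 1$.

\begin{lemma}\label{tubeLemma}
If $V \in \calV \setminus \calX$, then the vertices $Q \in \calQ_{6}$ for which $(Q,V)$ is not good have total mass $\lesssim \eta/\delta$.
\end{lemma}

\begin{proof}
Call $Q$ \emph{thin} if $|S_{Q}(V)| < \lambda\mu(Q)/4$, and \emph{thick} otherwise. By \eqref{shares}, the thin vertices have total mass at most $32\eta$. Let $\nu$ be the measure on $V$ which places mass $\mu(Q)$ at $\pi_{V}z_{Q}$ for each thin $Q$.

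Suppose that a thick vertex $Q$ fails the condition
\begin{equation}\label{thinMass} \nu(\overline{B}(\pi_{V}z_{Q},\rho)) \leq \delta\rho^{n}/\lambda \quad \text{for all } \rho \geq r_{Q}. \end{equation}
Then $S_{Q}(V) \subset \pi_{V}b_{Q} \subset \{\calM\nu > 4^{-n}\delta/\lambda\}$. The last set has measure $\lesssim \eta\lambda/\delta$, and the sets $S_{Q}(V)$ are disjoint. So the thick vertices failing \eqref{thinMass} have total mass $\lesssim \eta/\delta$.

It remains to check that $(Q,V)$ is good when $Q$ is thick and satisfies \eqref{thinMass}. Thin vertices contribute at most $\delta\rho^{n}/\lambda$ to $M_{V}(Q,\rho)$. Let $Q'$ be thick and far from $Q$. By \eqref{sep} with $i = 5$, the non-empty set $S_{Q}(V) \subset \pi_{V}b_{Q}$ misses $\pi_{V}B_{Q'}$, and the same holds with $Q$ and $Q'$ interchanged. Hence
\[ |\pi_{V}(z_{Q'} - z_{Q})| \geq 2\max\{r_{Q},r_{Q'}\}. \]
Thus $Q'$ does not contribute to $M_{V}(Q,r_{Q})$. If it contributes to $M_{V}(Q,\rho)$, then $S_{Q'}(V) \subset B(\pi_{V}z_{Q},2\rho)$. By thickness and disjointness, all such $Q'$ together have mass at most $4(4\rho)^{n}/\lambda$.
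\end{proof}

\subsection{The base plane}
Let $\calY_{Q}$ be the Borel set of those $V \in \calV \setminus \calX$ for which $(Q,V)$ is not good. By Lemma \ref{tubeLemma}, \eqref{level} and the weak type inequality,
\[ \gamma(\{\calM\one_{\calX} > \delta\}) \lesssim \frac{\eta}{\delta}\gamma(\calU) \quad \text{and} \quad \sum_{Q \in \calQ_{6}} \mu(Q)\gamma(\{\calM\one_{\calY_{Q}} > \delta\}) \lesssim \frac{\eta}{\delta^{2}}\gamma(\calU). \]
Since $\eta$ is small in terms of $\delta$, Chebyshev's inequality yields a plane $V_{0} \in \calU \setminus \calX$ with
\begin{equation}\label{basePlane} \calM\one_{\calX}(V_{0}) \leq \delta \quad \text{and} \quad \mu(\{Q \in \calQ_{6} : \calM\one_{\calY_{Q}}(V_{0}) > \delta\}) \leq \sqrt{\eta}. \end{equation}

From now on $\pi := \pi_{V_{0}}$ and $S_{Q} := S_{Q}(V_{0})$. We use the coordinates of Section \ref{s:prelim}, and write $y_{Q}$ for the $V_{0}^{\perp}$-component of $z_{Q}$. Define
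\[ \calG := \{Q \in \calQ_{6} : \calM\one_{\calY_{Q}}(V_{0}) \leq \delta \text{ and } |S_{Q}| \leq 4\lambda\mu(Q)\}, \]
\[ U := \pi E_{1}(R), \qquad S := \bigcup_{Q \in \calG} S_{Q} \subset U, \qquad S' := \{u \in S : \calM\one_{U \setminus S}(u) \leq \tfrac{1}{2}\}. \]
Recall that $\lambda \leq g(V_{0}) < 2\lambda$ and $\err(V_{0}) \leq \eta\lambda$. If $|S_{Q}| > 4\lambda\mu(Q)$, then $|S_{Q}| \leq 2(|S_{Q}| - g(V_{0})\mu(Q))$. So \eqref{shares} and \eqref{basePlane} give $\sum_{Q \notin \calG} |S_{Q}| \lesssim \sqrt{\eta}\lambda$. By \eqref{sandwich} with $i = 0$, we have $g(V_{0}) \leq |U| \leq g(V_{0}) + \eta\lambda$, while $\sum_{Q} |S_{Q}| \geq g(V_{0}) - 6\eta\lambda$. Hence $|U \setminus S| \lesssim \sqrt{\eta}\lambda$, and the weak type inequality gives
\begin{equation}\label{full} |U| \geq g(V_{0}) \geq \lambda \quad \text{and} \quad |U \setminus S'| \lesssim \sqrt{\eta}\lambda. \end{equation}

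For $u \in S_{Q}$ with $Q \in \calG$, write
\[ P_{i}(u) := Q^{i}, \qquad r_{i}(u) := r_{Q^{i}}, \qquad y(u) := y_{Q}. \]
The radii in a tower may vary a lot within one generation. The next property compensates for this. For $u \in S$, $1 \leq i \leq 5$ and $\rho \geq r_{i}(u)$,
\begin{equation}\label{whitney} P \in \calQ_{i + 1} \ \text{ and } \ \pi b_{P} \cap B(u,\rho) \neq \emptyset \quad \Longrightarrow \quad r_{P} \leq \rho. \end{equation}
Indeed, if $r_{P} > \rho$, then $u \in \pi B_{P}$. By \eqref{sep}, $P$ is then a child of $P_{i}(u)$, so $r_{P} \leq r_{i}(u) \leq \rho$, a contradiction.

\section{From light tubes to light cones}

Let $D(s)$ be the ball of radius $s$ around $V_{0}$ in $G(d,n)$.

\begin{definition}
A radius $s > 0$ is \emph{admissible} if
\[ \gamma(D(s') \setminus \calV) \leq \delta\gamma(D(s')), \qquad 0 < s' \leq s. \]
\end{definition}

All sufficiently small radii are admissible, because $g$ is continuous and $g(V_{0}) \geq \lambda$. The next lemma shows that the dimensional bound in \eqref{good} improves by the factor $\delta$ inside cones of admissible aperture.

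\begin{lemma}\label{coneLemma}
Let $s \leq 1$ be admissible, $Q \in \calG$, $\rho \geq r_{Q}$ and $r \geq 4\rho/s$. Let $\calF$ be the family of those $Q'$ far from $Q$ for which
\[ |\pi(z_{Q'} - z_{Q})| \leq \rho \quad \text{and} \quad r/2 \leq |y_{Q'} - y_{Q}| \leq r. \]
Then $\mu(\calF) \lesssim \delta\rho^{n}/\lambda$.
\end{lemma}

\begin{proof}
Put $\alpha := \rho/r \leq s/4$ and
\[ \Theta := \{\theta \in \R^{n \times m} : |\theta| < 4\alpha\}, \qquad G := \{\theta \in \Theta : (Q,V_{\theta}) \text{ is good}\}. \]
If $\theta \in \Theta \setminus G$, then $V_{\theta} \in D(4\alpha)$ lies outside $\calV$, or in $\calX$, or in $\calY_{Q}$. Each of these three sets has density at most $\delta$ in $D(4\alpha)$, by admissibility, \eqref{basePlane} and the definition of $\calG$. So $\Theta \setminus G$ has Lebesgue measure $\lesssim \delta\alpha^{nm}$. In particular, $G \neq \emptyset$ when $\delta$ is small.

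The function $\Delta(\theta) := \dist(\theta,G) + r_{Q}/r$ is $1$-Lipschitz, and $0 < \Delta \leq 9\alpha$ on $\Theta$. For $Q' \in \calF$, write $z_{Q'} - z_{Q} = (x,y)$ and define
\[ I(Q') := \int_{\Theta} \one_{\{|x - \theta y| \leq r\Delta(\theta)\}} \, \Delta(\theta)^{-n} \, d\theta. \]
We estimate $\sum_{Q' \in \calF} \mu(Q')I(Q')$ from below and from above.

For the lower bound, fix $Q' \in \calF$ and put $e := y/|y|$. Decompose $\theta$ orthogonally as $\theta^{\perp} + v \otimes e$, where $\theta^{\perp}e = 0$ and $v \in \R^{n}$. Then $x - \theta y = |y|(v_{\ast} - v)$, where $v_{\ast} := x/|y|$ satisfies $|v_{\ast}| \leq 2\alpha$. Fix $\theta^{\perp}$ with $|\theta^{\perp}| \leq \alpha$, and let $\Delta_{\ast} := \Delta(\theta^{\perp} + v_{\ast} \otimes e)$. Whenever $|v - v_{\ast}| < \Delta_{\ast}/9$, we have
\[ \theta \in \Theta, \qquad \Delta(\theta) \sim \Delta_{\ast}, \qquad |x - \theta y| \leq r\Delta_{\ast}/9 \leq r\Delta(\theta). \]
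So the integral with respect to $v$ is $\gtrsim 1$. Integrating over $\theta^{\perp}$, which ranges over a space of dimension $nm - n$, we obtain $I(Q') \gtrsim \alpha^{nm - n}$.

For the upper bound, fix $\theta \in \Theta$ and consider the total mass of those $Q' \in \calF$ with $|x - \theta y| \leq r\Delta(\theta)$. If $\theta \in G$, then $r\Delta(\theta) = r_{Q}$. By \eqref{chart} and \eqref{good}, the mass is at most
\[ M_{V_{\theta}}(Q,r_{Q}) \leq \delta(r\Delta(\theta))^{n}/\lambda. \]
If $\theta \notin G$, choose $\theta' \in G$ with $|\theta - \theta'| \leq \Delta(\theta)$. The vertices in question satisfy $|x - \theta'y| \leq 2r\Delta(\theta)$, so their mass is at most
\[ M_{V_{\theta'}}(Q,2r\Delta(\theta)) \lesssim (r\Delta(\theta))^{n}/\lambda. \]
Integrating over $\Theta$, and recalling the measure of $\Theta \setminus G$, we conclude that
\[ \alpha^{nm - n}\mu(\calF) \lesssim \sum_{Q' \in \calF} \mu(Q')I(Q') \lesssim \delta\alpha^{nm}r^{n}/\lambda. \]
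Since $\alpha r = \rho$, this is the claim.
\end{proof}

\section{Stable towers have flat vertices}\label{s:stable}

Let $s_{0} := \eta\lambda$, which is smaller than $1$ by \eqref{level}. In Parts I and II we fix an admissible radius $s \leq s_{0}$. We first construct $O(1/s)$-Lipschitz graphs, and then show that their slope is in effect much smaller than $1/s$. In Part III this will imply that $2s$ is admissible.

\subsection{Part I: Finding graphs}

\begin{lemma}\label{heightLemma}
If $\delta$ is small enough in terms of $d$, the following holds. Let $u \in S'$ and $\rho \geq r_{4}(u)$, and assume that $B(u,\rho) \subset U$. Then
\[ |y(u') - y(u)| \leq 16\rho/s, \qquad u' \in S \cap B(u,\rho). \]
\end{lemma}

\begin{proof}
Let $\calF$ consist of the vertices $Q \in \calG$ for which $S_{Q}$ meets $B(u,\rho)$. By the definition of $S'$, the sets $S_{Q}$, $Q \in \calF$, cover at least half of this ball. By the definition of $\calG$, it follows that
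\begin{equation}\label{heavy} \mu(\calF) \gtrsim \rho^{n}/\lambda. \end{equation}
By \eqref{whitney} with $i = 4$, every $Q \in \calF$ has $r_{Q} \leq r_{Q^{5}} \leq \rho$. In particular $|\pi z_{Q} - u| \leq 2\rho$.

Choose $Q_{1},Q_{2} \in \calF$ which maximise $r := |y_{Q_{1}} - y_{Q_{2}}|$, and suppose that $r > 16\rho/s$. For every $Q \in \calF$ there is $k \in \{1,2\}$ with $r/2 \leq |y_{Q} - y_{Q_{k}}| \leq r$. This $Q$ is far from $Q_{k}$, since otherwise $|z_{Q} - z_{Q_{k}}| \leq 2r_{Q^{5}} \leq 2\rho < r/2$. Also $|\pi(z_{Q} - z_{Q_{k}})| \leq 4\rho$. Applying Lemma \ref{coneLemma} to $Q_{1}$ and $Q_{2}$, with $4\rho$ in place of $\rho$, we get $\mu(\calF) \lesssim \delta\rho^{n}/\lambda$. For small $\delta$ this contradicts \eqref{heavy}.
\end{proof}

The parameter $\delta$ is now fixed. For $P \in \calQ_{1}$, let $D_{P} := B(\pi z_{P},10r_{P}) \subset U$. We claim that
\begin{equation}\label{fuzzy} |y(u) - y(u')| \leq \frac{32}{s}|u - u'| + r_{3}(u) + r_{3}(u'), \qquad u,u' \in S' \cap D_{P}. \end{equation}
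If $|u - u'| \geq r_{4}(u)$, apply Lemma \ref{heightLemma} with $\rho = 2|u - u'| \leq 40r_{P}$. This is allowed, because $B(u,\rho) \subset \pi B_{P} \subset U$. If $|u - u'| < r_{4}(u)$, then $u' \in \pi B_{P_{4}(u)}$. In that case \eqref{sep} gives $P_{3}(u') = P_{3}(u)$, and so $|y(u) - y(u')| \leq r_{3}(u) + r_{3}(u')$. This proves \eqref{fuzzy}.

By Lemma \ref{extension}, there is a map $f_{P} \colon V_{0} \to V_{0}^{\perp}$ with Lipschitz constant $\lesssim 1/s$ such that $|f_{P}(u) - y(u)| \leq \sqrt{m}\,r_{3}(u)$ on $S' \cap D_{P}$. The point $(u,y(u))$ lies within $2r_{3}(u)$ of $z_{P_{3}(u)}$, so
\begin{equation}\label{onGraph} (u,f_{P}(u)) \in B_{P_{3}(u)}, \qquad u \in S' \cap D_{P}. \end{equation}

\subsection{Part II: Improving the slope}
A graph of slope $1/s$ over most of $U$ is too large to fit into the balls $B_{P'}$, $P' \in \calQ_{3}$. To exploit this, define
\[ h := \one_{U \setminus S'} + s\sum_{P' \in \calQ_{3}} \one_{\pi B_{P'}}. \]
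By (T1), $\sum_{P' \in \calQ_{3}} r_{P'}^{n} \leq 1$. Since $s \leq \eta\lambda$, \eqref{full} gives $\int h \lesssim \sqrt{\eta}\lambda$. Put
\[ \tau := \eta^{1/(4n)} \quad \text{and} \quad S'' := \{u \in S' : \calM h(u) \leq \tau^{n}\}. \]
By \eqref{full} and the weak type inequality,
\begin{equation}\label{full2} |S''| \geq (1 - C\eta^{1/4})\lambda. \end{equation}

\begin{lemma}\label{slopeLemma}
Let $u \in S''$, $P := P_{1}(u)$ and $r_{2}(u) \leq \rho \leq 2r_{P}$. Then
\[ |f_{P}(u) - f_{P}(v)| \lesssim \tau\rho/s \quad \text{whenever } |v - u| \leq \rho. \]
\end{lemma}

\begin{proof}
Assume $v \neq u$. Let $w \in V_{0}$ be orthogonal to $v - u$, with $|w| < \tau\rho$. The segment $\ell_{w} := [u + w,v + w]$ lies in $B(u,2\rho) \subset D_{P} \subset U$. Let $\calF_{w}$ be the family of those $P' \in \calQ_{3}$ for which $\pi b_{P'}$ meets $\ell_{w}$.

By \eqref{onGraph}, the connected set $f_{P}(\ell_{w})$ is covered by $f_{P}(\ell_{w} \setminus S')$ and the balls $B(y_{P'},100d\,r_{P'})$, $P' \in \calF_{w}$. The diameter of a connected set is at most its one-dimensional Hausdorff content, so
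\[ |f_{P}(u + w) - f_{P}(v + w)| \lesssim s^{-1}\calH^{1}(\ell_{w} \setminus S') + \sum_{P' \in \calF_{w}} r_{P'}. \]
By \eqref{whitney} with $i = 2$, each $P' \in \calF_{w}$ has $r_{P'} \leq 2\rho$. Hence the line $L_{w}$ containing $\ell_{w}$ meets $\pi B_{P'} \cap B(u,4\rho)$ in length at least $r_{P'}$. Using also the Lipschitz bound for $f_{P}$ to remove the shift by $w$, we obtain
\[ |f_{P}(u) - f_{P}(v)| \lesssim \frac{\tau\rho}{s} + \frac{1}{s}\int_{L_{w} \cap B(u,4\rho)} h \, d\calH^{1}. \]
Now average over the $(n - 1)$-dimensional ball of vectors $w$; if $n = 1$, simply take $w = 0$. The average of the last integral is
\[ \lesssim (\tau\rho)^{1 - n}\int_{B(u,4\rho)} h \lesssim \tau^{1 - n}\rho\,\calM h(u) \leq \tau\rho. \qedhere \]
\end{proof}

\begin{lemma}\label{growth}
If $\eta$ is small enough, then $g(V) + \err(V) \geq \tfrac{3}{4}\lambda$ for all $V \in D(2s)$.
\end{lemma}

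\begin{proof}
Fix $V \in D(2s)$ and $P \in \calQ_{1}$, and let $S''_{P} := \{u \in S'' : P_{1}(u) = P\} \subset \pi b_{P}$. For $u,u' \in S''_{P}$, Lemma \ref{slopeLemma} with $\rho = \max\{|u - u'|,r_{2}(u)\}$ gives
\[ |f_{P}(u) - f_{P}(u')| \lesssim \frac{\tau}{s}\big(|u - u'| + r_{2}(u) + r_{2}(u')\big). \]
By Lemma \ref{extension}, there is a map $\tilde{f}$ with Lipschitz constant $\lesssim \tau/s$ such that $|\tilde{f}(u) - f_{P}(u)| \lesssim \tau r_{2}(u)/s$ on $S''_{P}$. Define $\Phi(u) := \pi_{V}(u,\tilde{f}(u))$.

Since $\|\pi_{V} - \pi\| \leq 2s$ and $s \lesssim \tau$, we have $|\Phi(u) - \Phi(u')| \geq (1 - C\tau)|u - u'|$. Therefore
\[ |\Phi(S''_{P})| \geq (1 - C\tau)^{n}|S''_{P}|. \]
Next, let $u \in S''_{P}$. By \eqref{onGraph} and (T2), $(u,f_{P}(u)) \in b_{P_{2}(u)}$. The projection $\pi_{V}$ shrinks vectors in $V_{0}^{\perp}$ by at least the factor $2s$, so
\[ |\Phi(u) - \pi_{V}z_{P_{2}(u)}| \leq r_{2}(u) + 2s|\tilde{f}(u) - f_{P}(u)| \leq (1 + C\tau)r_{2}(u). \]
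For small $\eta$, this shows that $\Phi(u) \in \pi_{V}B_{P_{2}(u)} \subset \pi_{V}E_{1}(P)$. Thus $\mu(P)g_{P}(V) \geq (1 - C\tau)^{n}|S''_{P}|$. Summing over $P \in \calQ_{1}$, and using \eqref{sandwich} and \eqref{full2}, we get
\[ g(V) + \err(V) \geq (1 - C\tau)^{n}(1 - C\eta^{1/4})\lambda \geq \tfrac{3}{4}\lambda. \qedhere \]
\end{proof}

\subsection{Part III: Conclusion}
Let $s \leq s_{0}$ be admissible. If $V \in D(2s) \setminus \calV$, then $g(V) < \lambda/2$, so Lemma \ref{growth} gives $\err(V) > \lambda/4 \geq \eta\lambda$. In other words, $D(2s) \setminus \calV \subset \calX$. By \eqref{basePlane}, the set $\calX$ has density at most $\delta$ in every ball centred at $V_{0}$. Hence $2s$ is admissible.

Since all small radii are admissible, repeated doubling shows that $s_{0}$ is admissible. Apply Part I with $s = s_{0}$. For each $P \in \calQ_{1}$, the graph $\Gamma_{P}$ of $f_{P}$ has Lipschitz constant $\lesssim 1/(\eta\lambda) \lesssim 1/(\eta F)$.

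Let $\calG'$ be the family of those $Q \in \calG$ for which $S_{Q}$ meets $S'$. By \eqref{shares} and \eqref{full},
\[ g(V_{0})\mu(\calG') + 8\eta\lambda \geq |S'| \geq g(V_{0}) - C\sqrt{\eta}\lambda. \]
So $\mu(\calG') \geq \tfrac{1}{2}$ if $\eta$ is small. For $Q \in \calG'$, \eqref{onGraph} shows that $\Gamma_{Q^{1}}$ meets $B_{Q^{3}} \subset B_{Q^{2}}$. By (T1),
\[ \sum_{P \in \calQ_{1}} \mu(\{P' \in \ch_{1}(P) : B_{P'} \cap \Gamma_{P} \neq \emptyset\}) \geq \mu(\calG') \geq \tfrac{1}{2}\sum_{P \in \calQ_{1}} \mu(P). \]
Consequently some $P \in \calQ_{1}$ is $(1,C/(\eta F))$-flat. In the original tower, this vertex is $(t,C/(\eta F))$-flat. As $\eta$ depends only on $d$, Proposition \ref{mainProp} is proved, and with it Theorems \ref{main} and \ref{mainBeta}. \qed

\appendix

\section{The exponential loss is necessary}\label{appA}

The following example is an iterated square wave, similar in spirit to Murai's cranks \cite{Mu}. All implicit constants in this appendix are absolute.

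\begin{proposition}
For all integers $N,L \geq 1$ there is a $1$-regular set $E \subset \R^{2}$, with constant $\sim 1$ and diameter $\sim 1$, such that $\Fav(E) \gtrsim 1/N$ and
\[ \calH^{1}(E \cap \Gamma) \leq (2/3)^{N} \]
for every $L$-Lipschitz graph $\Gamma$.
\end{proposition}

\begin{proof}
Let $k := 100L$ and $q := k^{2}$. For $x \in [0,1)$, let $e_{j}(x) \in \{0,1\}$ be the parity of the $j$th digit of $x$ in base $q$, and set
\[ y(x) := \frac{1}{k}\sum_{j = 1}^{N} q^{1 - j}e_{j}(x). \]
Let $E$ be the closure of the graph of $y$. It consists of $q^{N}$ horizontal segments of length $q^{-N}$. A \emph{piece} of generation $j$ is the closure of the graph over a $q$-adic interval of length $q^{-j}$. Its height is at most $2q^{-j}/k$.

\emph{Regularity.} Clearly $\calH^{1}(E \cap B(z,r)) \leq 2r$. Let $z \in E$ and $r \leq 1$. If $r \leq 4q^{-N}$, the segment containing $z$ gives the lower bound. Otherwise $4q^{-j} < r \leq 4q^{1 - j}$ for some $1 \leq j \leq N$. Take a piece of generation $j$ containing $z$, and the pieces with the same parent and parity within horizontal distance $r/4$ of it. They lie in $B(z,r)$ and have total length $\gtrsim r$.

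\emph{Projections.} For $|\theta| \leq 1$, let $f_{\theta}$ be the sum of the indicator functions of the images of the $q^{N}$ segments under $(x,y) \mapsto x - \theta y$. Then $\int f_{\theta} = 1$. Distinct segments at the same height have essentially disjoint images, so
\[ \int_{-1}^{1} \int f_{\theta}^{2} \, dx \, d\theta = 2 + \iint_{\{0 < |x - x'| \leq |y(x) - y(x')|\}} \frac{dx \, dx'}{|y(x) - y(x')|}. \]
If $j$ is the first index with $e_{j}(x) \neq e_{j}(x')$, then $|y(x) - y(x')| \sim q^{1 - j}/k$. Each $j \leq N$ thus contributes $\lesssim 1$ to the last integral. The Cauchy--Schwarz inequality now gives $\Fav(E) \gtrsim 1/N$.

\emph{Graphs.} It suffices to show that an $L$-Lipschitz graph $\Gamma$ meets at most $2q/3$ of the children of any piece, since $\Gamma$ then meets at most $(2q/3)^{N}$ segments. After rescaling and translating, the $i$th child, $0 \leq i < q$, lies within $2/q$ of the point $p_{i} := (i/q,(i \bmod 2)/k)$. Let $\Gamma$ be a graph over the line $V$ with unit normal $(\cos\phi,\sin\phi)$. Then
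\begin{equation}\label{graphIneq} |\pi_{V}(z - z')| \geq |z - z'|/(2L), \qquad z,z' \in \Gamma. \end{equation}

If $|\sin\phi| \leq 1/(4L)$, then \eqref{graphIneq} forces any two points of $\Gamma$ in the piece to have horizontal distance at most $8L/k$. So $\Gamma$ meets at most $8Lk + 2 \leq 2q/3$ children.

Otherwise $|\cot\phi| \leq 4L$. Choose an odd integer $l$ with $|l - k\cot\phi| \leq 1$. For even $i$ with $0 \leq i,i + l < q$, we have $|\pi_{V}(p_{i + l} - p_{i})| \leq 1/q$. Points $z,z'$ in the children $i$ and $i + l$ then satisfy $|\pi_{V}(z - z')| \leq 5/q$ and $|z - z'| \geq 1/(2k)$, which is incompatible with \eqref{graphIneq}. There are at least $q/2 - 4Lk - 1 \geq q/3$ disjoint pairs of this kind, and $\Gamma$ misses a child in each.
\end{proof}

\end{document}
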